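\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\QCoh}{\mathbf{QCoh}}
\newcommand{\Rep}{\mathbf{Rep}}
\newcommand{\Vect}{\mathbf{Vect}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\one}{\mathbf{1}}
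\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Bbbb}{\mathscr{B}}
\newcommand{\Mmm}{\mathscr{M}}
\newcommand{\Nnn}{\mathscr{N}}
\newcommand{\Rrr}{\mathscr{R}}
\newcommand{\Uuu}{\mathscr{U}}
\newcommand{\Yyy}{\mathscr{Y}}
\newcommand{\Fam}{\mathfrak{M}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\wed}{{\textstyle\bigwedge}}

\title{\bf A non-abelian Fourier--Mukai transform for $\Lambda$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety of any dimension and $G$ a reductive group. We prove a non-abelian version of the Laumon--Rothstein equivalence: quasi-coherent sheaves on the stack of flat $G$-bundles on $X$ correspond to compatible systems of $D$-modules on the powers of $X$ that satisfy one explicit vanishing condition.

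This comes from a universal property of the moduli stacks of $\Lambda$-modules, which also covers Higgs bundles. A family with coefficients in a tensor category is pulled back from a bounded part of the moduli stack if and only if its coherent cohomology is killed by a Schur functor. We deduce that every action of Hecke functors on the $D$-modules of a smooth variety has a spectral decomposition over the moduli stack.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety and $A^\natural$ the moduli space of flat line bundles on it. Laumon \cite{laumon} and Rothstein \cite{rothstein} showed that integration against the universal line bundle identifies quasi-coherent sheaves on $A^\natural$ with $D$-modules on $A$. Polishchuk and Rothstein \cite{PR} extended the equivalence to other $D$-algebras $\Lambda$. Franco and Tortella \cite{FT} used this extension to describe moduli spaces of $\Lambda$-modules on $A$ as symmetric products and Hilbert schemes.

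These results rest on the group law of $A$, but the transform can be written down without it. Let $X$ be a smooth connected complex projective variety of dimension $d \geq 1$, let $\Lambda$ be the enveloping algebra of a Lie algebroid $\LL$ on $X$, and let $G$ be a reductive group. Denote by $\Mmm = \Mmm_X(\Lambda, G)$ the derived stack of $G$-bundles with a flat $\LL$-connection. For $\Lambda = \Dd_X$, $\Sym^\bullet(\Tt X)$ and $\Oo_X$, one gets flat bundles, Higgs bundles and plain $G$-bundles. Given a finite set $I$ and a representation $U$ of $G^I$, the universal family defines a bundle $\Ee_I(U)$ on $\Mmm \times X^I$. To a quasi-coherent sheaf $\Ff$ on $\Mmm$, or on an open part of it, one attaches the $\Lambda^{\boxtimes I}$-modules
\begin{equation} \label{eq Phi}
\Phi(\Ff)_I(U) := \mathbf{R}p_{I*}\big(\Ff \otimes \Ee_I(U)\big),
\end{equation}
where $p_I$ always denotes the projection to $X^I$. These modules are compatible with pull-back along the maps $X^J \to X^I$ induced by maps $I \to J$. We call any collection $F = (F_I)$ with such compatibilities a {\em fusion system}. For $X = A$, $G = \GG_m$ and a sheaf on $A^\natural$, all the modules \eqref{eq Phi} are pull-backs of the Laumon--Rothstein transform under the maps $(x_i) \mapsto \sum a_i x_i$.

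When $X$ is a curve and $\Lambda = \Dd_X$, the functor $\Phi$ is known to be fully faithful \cite[Proposition 4.3.4]{outline}. Under the geometric Langlands equivalence \cite{GLC} it takes an automorphic $D$-module to its Whittaker coefficients. Not every fusion system is in the image, however (see Remark \ref{rm not automatic}). Describing the image is the geometric form of the problem solved by converse theorems for automorphic forms.

The same difficulty appears in the spectral theory of Hecke functors. Fusion systems are the linear functionals on a tensor category $\Hh = \Hh_X(\Lambda, G)$, the {\em Hecke category}, and an action of $\Hh$ is a commuting family of Hecke functors parametrized by $X$. A {\em spectral decomposition} of the action is a factorization through $\Hh \to \QCoh(\Mmm)$. In the Betti and $\ell$-adic theories, a locally constant family of Hecke functors on any category has a spectral decomposition \cite{NY, AGKRRV, FS}. In the De Rham theory a spectral decomposition need not exist. For $D$-modules on the stack of bundles over a curve it does exist, by a theorem of Gaitsgory \cite[Section 4.5]{outline} which generalizes the vanishing conjecture of \cite{FGV}, proved in \cite{vanishing}. The proof uses opers and representations of affine Lie algebras; see \cite{faergeman} for the tamely ramified case.

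\

In this article we determine the image of $\Phi$ and the Hecke actions that have a spectral decomposition, for $X$ of any dimension. Fix a very ample line bundle $\Oo_X(1)$ and a faithful representation $V$ of $G$, of dimension $n$.

\begin{theorem} \label{tm equivalence}
Let $\Lambda = \Dd_X$. Choose $m$ such that $H^i(X, E(j)) = 0$ for $i > 0$, $j \geq m$ and every flat bundle $E$ of rank $n$. Put $\Gg = \bigoplus_{j=0}^d \Oo_X(m+j)$ and let $K$ be a set with $n\chi(\Gg) + 1$ elements. Then $\Phi$ is an equivalence between $\QCoh(\Mmm)$ and the full subcategory of those fusion systems $F$ such that
\begin{equation} \label{eq vanishing}
\mathbf{R}p_{I*} \Big( F_{K \sqcup I}\big(V^{\boxtimes K} \boxtimes U\big) \otimes \Gg^{\boxtimes K} \Big)^{\mathrm{sgn}} = 0
\end{equation}
for all $I$ and all $U \in \Rep(G^I)$. Here the direct image is that of $\Oo$-modules, and $\mathrm{sgn}$ denotes the part on which the permutations of $K$ act by their sign.
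\end{theorem}

Condition \eqref{eq vanishing} is the vanishing of one exterior power in $\Hh$. Indeed, $\Hh$ carries a tautological family $\Ee$ on $X$, and we can form the objects
\[
W_j := \RG(X, \Ee_V(j)) \in \Hh .
\]
They control the spectral decomposition for every $\Lambda$. In general $\Mmm$ is not quasi-compact, and one works with quasi-compact open substacks, such as that of semistable Higgs bundles with fixed Chern classes.

\begin{theorem} \label{tm criterion}
For every quasi-compact open substack $\Uuu \subset \Mmm$, the category $\QCoh(\Uuu)$ is the quotient of $\Hh$ by the tensor ideal generated by one compact object. An action of $\Hh$ factors through $\QCoh(\Uuu)$ for some such $\Uuu$ if and only if, for some partition $\lambda$, the Schur functors $S_\lambda(W_0), \dots, S_\lambda(W_d)$ act by zero.
\end{theorem}

This condition can be checked without knowing how the Hecke functors were constructed. It is forced by the size of the category on which they act, and also by exactness.

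\begin{theorem} \label{tm automatic}
An action of $\Hh$ on a category $\Cc$ factors through $\QCoh(\Uuu)$, for some quasi-compact open $\Uuu \subset \Mmm$, in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item \label{it finite} $\Cc$ is the category of $D$-modules or of quasi-coherent sheaves on a smooth variety, or the category of modules over a smooth and proper dg algebra.
\item \label{it exact} $\Cc$ is the category of modules over any associative algebra, or connective dg algebra, and the Hecke functors $\Cc \to \Cc \otimes \QCoh(X)$ of $V$ and $V^*$ are right t-exact.
\end{enumerate}
For $\Lambda = \Dd_X$ one can take $\Uuu = \Mmm$, and the factorization is unique.
\end{theorem}

When $X$ is a curve, the vanishing statement of \cite{FGV} and the existence of Hecke eigenobjects therefore hold for all of these actions (Corollary \ref{co curves}). To our knowledge the three theorems are new even for curves. They have two limitations. Theorem \ref{tm automatic} does not contain Gaitsgory's theorem, which concerns a non-quasi-compact stack. And for $d \geq 2$ we do not realize the category of Theorem \ref{tm equivalence} as the $D$-modules on a single space.

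The proofs start from the study of $\Lambda$-modules with coefficients in a tensor category. We show that the vanishing of a Schur functor plays the role that boundedness plays in Simpson's construction \cite{simpson} of the moduli space. Two ideas come from Deligne's work on abelian tensor categories \cite{deligne}: an object killed by a Schur functor splits over a non-zero algebra, and an object of exponential growth is killed by a Schur functor. We also use Iwanari's universal property of $\Rep(\GL_k)$ \cite{iwanari}, and a presentation of bounded families by modules over a finite-dimensional algebra, as in \cite{beilinson, BCHR}. The growth estimate behind Theorem \ref{tm automatic}\ref{it finite} is in the spirit of categorical entropy \cite{DHKK}, and needs the degree bounds of Chistov and Grigoriev \cite{CG}. Deducing vanishing from exactness is the strategy of \cite{vanishing}, although our argument is a different one.

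\

Section \ref{sc review} collects the background on tensor categories, Hecke categories and Schur functors. In Section \ref{sc moduli} we establish the universal property of the moduli stack, and deduce Theorems \ref{tm equivalence} and \ref{tm criterion}. Section \ref{sc spectral} contains the proof of Theorem \ref{tm automatic} and its consequences for curves.

\section{Tensor categories and $\Lambda$-modules}
\label{sc review}

\subsection{Tensor categories}
\label{sc tensor}

We work over $\CC$. A {\em category} is a presentable stable $\CC$-linear $\infty$-category, and functors between categories preserve colimits. Thus $\QCoh$, $\Mod$, $\Rep$ and $\Vect$ denote unbounded derived categories. Degrees are cohomological, and {\em connective} means concentrated in degrees $\leq 0$. Our general references are \cite{HA, GR}.

A {\em tensor category} $\Aa$ is a symmetric monoidal category whose product preserves colimits in each variable. We call it {\em rigid} if its unit $\one$ is compact and it is generated by dualizable objects. In that case compact and dualizable objects coincide, and $a \mapsto \mathbf{R}\mathrm{Hom}(\one, a \otimes -)$ identifies $\Aa$ with the category of functors $\Aa \to \Vect$.

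For a set $S$ of dualizable objects, $\Aa/\langle S \rangle$ is the quotient by the localizing tensor ideal they generate. Tensor functors out of it, and its actions, are those of $\Aa$ that kill $S$. If $\Aa$ is rigid, so is the quotient, and for each compact object $Q$ of the quotient, $Q \oplus Q[1]$ lifts to a compact object of $\Aa$ \cite{neeman}. Hence two successive quotients by one compact object amount to a quotient by one compact object.

For a derived stack $\Yyy$, we write
\[
\Yyy(\Aa) := \Map^\otimes(\QCoh(\Yyy), \Aa)
\]
for the space of tensor functors. A {\em subspace} will always be a union of connected components. We say that $W \in \Aa$ {\em has rank $k$} if $\wed^{k+1} W = 0$ and $\wed^k W$ is invertible. The following three facts will be used.

\begin{enumerate}[label=(T\arabic*)]
\item \label{T1} Evaluation at the standard representation identifies $B\GL_k(\Aa)$ with the space of objects of $\Aa$ of rank $k$ \cite[Section 3]{iwanari}.
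\item \label{T2} The assignment $C \mapsto \Mod_C(\Aa)$, from commutative algebras in $\Aa$ to tensor categories under $\Aa$, is fully faithful. Extending a tensor functor $\varphi$ from $\Aa$ to $\Mod_C(\Aa)$ amounts to giving an algebra map $\varphi(C) \to \one$ \cite[Section 4.8.5]{HA}.
\item \label{T3} Let $\Yyy$ be the quotient of a quasi-affine derived scheme by a reductive group. A quasi-compact open $\Yyy' \subset \Yyy$ is the complement of the zero locus of a section of a vector bundle. If $\mathcal{K}$ is the Koszul complex of this section, then $\QCoh(\Yyy') = \QCoh(\Yyy)/\langle \mathcal{K} \rangle$. So $\Yyy'(\Aa)$ is the subspace of those $\varphi \in \Yyy(\Aa)$ with $\varphi(\mathcal{K}) = 0$.
\end{enumerate}

Let $Z$ be smooth and projective of pure dimension $e$. By Serre duality, the pull-back $\Aa \to \Aa \otimes \QCoh(Z)$ has right adjoint $\RG(Z, -)$ and left adjoint
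\begin{equation} \label{eq left adjoint}
\Gamma_\sharp := \RG(Z, - \otimes \omega_Z)[e].
\end{equation}
Both are $\Aa$-linear and commute with change of $\Aa$. Therefore, if $E$ is dualizable, so is $\RG(Z, E)$, with dual $\Gamma_\sharp(E^\vee)$. Note that $\Gamma_\sharp$ takes connective complexes to connective complexes.

\subsection{$\Lambda$-modules with coefficients}

Let $\LL$ be a Lie algebroid on $X$, locally free of finite rank, and $\Lambda$ its enveloping algebra. The tensor product of flat $\LL$-connections makes $\Mod(\Lambda)$ a compactly generated tensor category, and $\Mod(\Lambda)^{\otimes I} = \Mod(\Lambda^{\boxtimes I})$. The forgetful functor to $\QCoh(X)$ is a monadic tensor functor. Its left adjoint $\Lambda \otimes_{\Oo_X} -$ satisfies the projection formula. These properties persist after tensoring with a tensor category $\Aa$. In particular the forgetful functor commutes with internal Homs, so it detects invertible objects.

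\begin{definition}
A {\em family with coefficients in $\Aa$} is a tensor functor
\[
\Ee : \Rep(G) \longrightarrow \Aa \otimes \Mod(\Lambda), \qquad U \longmapsto \Ee_U.
\]
We denote by $\Fam(\Aa)$ the space of such families, and put $W_j(\Ee) = \RG(X, \Ee_V(j))$. This is a dualizable object of $\Aa$.
\end{definition}

For a connective commutative dg algebra $R$, a morphism $\Spec(R) \to \Mmm$ is a family with coefficients in $\Mod(R)$ such that $\Ee_V$ is a vector bundle on $\Spec(R) \times X$. The same then holds for every finite-dimensional representation in place of $V$, since irreducible representations are summands of tensor products of $V$ and $V^*$. The universal family gives maps $\Uuu(\Aa) \to \Fam(\Aa)$ for all open $\Uuu \subset \Mmm$.

\subsection{The Hecke category}

We recall a construction from \cite[Section 8.2]{AGKRRV}. Since $\Mod(\Lambda)$ is dualizable, the functor $\Fam$ is corepresented by the tensor category
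\begin{equation} \label{eq Hecke}
\Hh = \mathop{\mathrm{colim}}_{I \to J} \ \Rep(G^I) \otimes \Mod(\Lambda^{\boxtimes J})^\vee,
\end{equation}
the colimit being taken over the twisted arrows of the category of finite sets. For $\Lambda = \Dd_X$ this category is usually written $\Rep(G)_{\mathrm{Ran}}$. Let $\Ee \in \Fam(\Hh)$ be the tautological family. Its external powers are functors $\Ee_I : \Rep(G^I) \to \Hh \otimes \Mod(\Lambda^{\boxtimes I})$.

An action of $\Hh$ on $\Cc$ is the same as a collection of monoidal functors
\[
\Rep(G^I) \longrightarrow \End(\Cc) \otimes \Mod(\Lambda^{\boxtimes I}),
\]
natural in $I$. We write $Q * c$ for the action, and $H_U : \Cc \to \Cc \otimes \Mod(\Lambda)$ for the Hecke functor given by $\Ee_U$.

\begin{definition}
A {\em fusion system} is a collection of functors $F_I : \Rep(G^I) \to \Mod(\Lambda^{\boxtimes I})$, natural in the finite set $I$. A map $I \to J$ acts on the source by restriction along $G^J \to G^I$, and on the target by pull-back along $X^J \to X^I$.
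\end{definition}

By \eqref{eq Hecke}, fusion systems are the same as functors $F : \Hh \to \Vect$, through the formula $F_I = (F \otimes \mathrm{id}) \circ \Ee_I$.

\begin{lemma} \label{lm rigid}
The tensor category $\Hh$ is rigid. It is generated by the objects $\RG(X^I, \Ee_I(U) \otimes \Ff)$, with $U$ finite-dimensional and $\Ff$ perfect.
\end{lemma}

\begin{proof}
Pull-back of $\Oo$-modules along a map of smooth projective varieties preserves limits. Hence so do the pull-backs $\Mod(\Lambda^{\boxtimes I}) \to \Mod(\Lambda^{\boxtimes J})$. They therefore have left adjoints, and their duals preserve compact objects. So all the transition functors in \eqref{eq Hecke} preserve compact objects, and the images of compact generators of the terms are compact generators of $\Hh$. These are the objects in the statement. They are dualizable, and the unit occurs for $I = \emptyset$.
\end{proof}

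\subsection{Schur functors}

For a partition $\lambda$ of $N$, let $f_\lambda$ be the dimension of the corresponding irreducible representation of the symmetric group. For $Q$ in a tensor category one has
\begin{equation} \label{eq Schur-Weyl}
Q^{\otimes N} \cong \bigoplus_{|\lambda| = N} S_\lambda(Q)^{\oplus f_\lambda}.
\end{equation}
The object $Q$ is {\em Schur-finite} if $S_\lambda(Q) = 0$ for some $\lambda$. Then $S_\mu(Q) = 0$ for all $\mu \supset \lambda$. Given a cofibre sequence $Q' \to Q \to Q''$, the object $S_\lambda(Q)$ has a finite filtration with associated graded
\begin{equation} \label{eq LR}
\bigoplus_{\mu, \nu} \big( S_\mu(Q') \otimes S_\nu(Q'') \big)^{\oplus c^\lambda_{\mu\nu}},
\end{equation}
where the $c^\lambda_{\mu\nu}$ are the Littlewood--Richardson coefficients. Schur-finite objects form a thick subcategory, and the dual of a dualizable Schur-finite object is Schur-finite; see \cite[Section 1]{deligne} and \cite{mazza}.

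Two consequences will be needed. A perfect complex on a quasi-compact algebraic stack is Schur-finite, as one sees on an affine cover. Also, if $d+1$ consecutive objects $W_j(\Ee)$ are Schur-finite, then all of them are. This follows from the Koszul complex of $d+1$ sections of $\Oo_X(1)$ with no common zero.

\begin{remark} \label{rm not automatic}
The objects $W_j$ need not be Schur-finite in $\Hh$. Take $\Lambda = \Dd_X$, $G = \GG_m$ and $V$ the standard character. For a character $a \in \ZZ^I$, let $Z_a \subset X^I$ be the closed set where the zero-cycle $\sum a_i x_i$ is zero. The local cohomology complexes $F_I(a)$ of $\Oo_{X^I}$ along $Z_a$ form a fusion system, since local cohomology commutes with pull-back. Take $|I| = |K|$ and $U = (-1, \dots, -1)$. Over the generic point of $X^I$, the support of $F_{K \sqcup I}(V^{\boxtimes K} \boxtimes U)$ consists of $|K|!$ points, which the permutations of $K$ permute simply transitively. So every irreducible representation occurs in the direct image. Thus \eqref{eq vanishing} fails, and no $S_\lambda(W_j)$ is zero. In particular the action of $\Hh$ on itself has no spectral decomposition.
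\end{remark}

\section{Moduli of $\Lambda$-modules over tensor categories}
\label{sc moduli}

\subsection{Points of a tensor category}

In this section we show that a tensor category generated by Schur-finite objects has enough points. The first construction is taken from \cite[Section 2]{deligne}.

Let $Q \in \Aa$ be dualizable. The coevaluation $\one \to Q \otimes Q^\vee$ defines an element $\delta$ of the commutative algebra $\Sym(Q \oplus Q^\vee)$. Set
\[
B(Q) := \Sym(Q \oplus Q^\vee)[\delta^{-1}], \qquad B^+(Q) := B(Q) \times B(Q[1]).
\]
These constructions commute with tensor functors.

\begin{lemma} \label{lm splitting}
The $B(Q)$-module $B(Q) \otimes Q$ has $B(Q)$ as a direct summand. If $\one$ is compact, then $B^+(Q) = 0$ if and only if $Q = 0$.
\end{lemma}

\begin{proof}
The maps $Q^\vee \to B(Q)$ and $Q \to B(Q)$ give module maps $B(Q) \to B(Q) \otimes Q \to B(Q)$. Their composite is $\delta$, which proves the first statement.

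If $\one$ is compact, then $B(Q) = 0$ exactly when $\delta^N = 0$ for some $N$. The element $\delta^N$ is the coevaluation of $\Sym^N Q$, so this happens exactly when $\Sym^N Q = 0$. Hence $B^+(Q) = 0$ if and only if $\Sym^N Q = \wed^N Q = 0$ for some $N$. In that case $Q^{\otimes N^2} = 0$ by \eqref{eq Schur-Weyl}, because a partition of $N^2$ has a row or a column of length at least $N$. Since $Q$ is a retract of $Q \otimes (Q^\vee \otimes Q)^{\otimes j}$ for all $j$, we get $Q = 0$.
\end{proof}

A {\em periodic field} is a dg algebra $\kappa = k[u^{\pm 1}]$, with $k$ a field extension of $\CC$ and $u$ of degree $-2$. The next lemma is the rational case of the Nullstellensatz of \cite{BSY}.

\begin{lemma} \label{lm nullstellensatz}
Every non-zero commutative dg algebra $R$ maps to a periodic field.
\end{lemma}

\begin{proof}
Replace $R$ by $R[u^{\pm 1}]$. Let $a$ be a class of degree $-1$, or a non-invertible class of degree $0$, and let $\CC[a]$ be the free graded-commutative algebra on it. Then $R' = R \otimes_{\CC[a]} \CC$ is non-zero. Indeed, in the first case $R$ is an extension of $R'$ by $R'[1]$, and in the second $R'$ is the cone of $a$.

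A filtered colimit of non-zero algebras is non-zero. By transfinite iteration we may therefore assume that $R$ has no odd cohomology and that $H^0(R) = k$ is a field. Lifting a transcendence basis gives a map $k_0 \to R$ from a purely transcendental subfield. It extends to $k$, since $k$ is ind-\'etale over $k_0$. The resulting map $k[u^{\pm 1}] \to R$ is an isomorphism.
\end{proof}

\begin{definition}
A tensor category is {\em moderate} if its unit is compact and it is generated, under colimits, shifts and tensor products, by finitely many dualizable Schur-finite objects. A {\em point} of it is a tensor functor $x$ to $\Mod(\kappa)$, for $\kappa$ a periodic field.
\end{definition}

A moderate category is rigid. Its quotients by compact objects, and the categories of modules over its commutative algebras, are again moderate.

\begin{proposition} \label{pr points}
Let $\Aa$ be moderate.
\begin{enumerate}[label=(\roman*)]
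\item \label{it detect} A commutative algebra or a dualizable object that vanishes at every point is zero.
\item \label{it compact} Let $(Q_i)$ be a set of dualizable objects such that every point kills some $Q_i$. Then a finite subset has the same property.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that $\Aa$ has a point if $\Aa \neq 0$. Let $Q \neq 0$ be one of the generators, with $S_\lambda(Q) = 0$. By Lemma \ref{lm splitting}, after passing to modules over a non-zero algebra, we can split off $\one$ or $\one[-1]$ from $Q$. Repeat this with the complement as long as it is non-zero. The process stops, because $S_\lambda(\CC^a \oplus \CC[-1]^b) \neq 0$ once $a + b \geq 2|\lambda|$. Treating all the generators in turn, we find a non-zero algebra $B$ over which each of them is a sum of shifts of the unit. Then $\Mod_B(\Aa)$ is generated by its compact unit, so it is $\Mod(R)$ for a non-zero commutative dg algebra $R$. Lemma \ref{lm nullstellensatz} gives a point.

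If $C$ is a non-zero commutative algebra, a point of $\Mod_C(\Aa)$ gives a point $x$ of $\Aa$ with an algebra map $x(C) \to \kappa$. So $x(C) \neq 0$. For a dualizable object $Q$, apply this to $B^+(Q)$. This proves \ref{it detect}.

For \ref{it compact}, the algebra $\bigotimes_i B^+(Q_i)$ vanishes at every point, so it is zero. As $\one$ is compact, a finite subproduct is zero. A tensor product of non-zero $\kappa$-modules is non-zero. Hence every point kills one of the finitely many factors $B^+(Q_i)$, and then it kills $Q_i$.
\end{proof}

\subsection{Regular $\Lambda$-modules}

Next we compute $\Uuu(\Aa)$ for some standard open substacks $\Uuu \subset \Mmm$. We build them from classifying stacks by a sequence of affine morphisms and open immersions.

Let $\Yyy$ be a derived algebraic stack. Consider functors from tensor categories $\Aa$ under $\QCoh(\Yyy)$ to spaces, and denote base change to $\Aa$ by a subscript. We call such a functor {\em affine} if it is the space of algebra maps $C_\Aa \to \one$, for a {\em connective} commutative algebra $C \in \QCoh(\Yyy)$. By \ref{T2} it is then the fibre of $\Yyy'(\Aa) \to \Yyy(\Aa)$, where $\Yyy' = \Spec_\Yyy(C)$.

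Limits of affine functors are affine. Indeed, a diagram of such functors comes from a diagram of algebras by \ref{T2}, and colimits of connective algebras are connective. The basic example is
\begin{equation} \label{eq basic affine}
\Aa \longmapsto \Map_{\Aa \otimes \QCoh(Z)}(N_\Aa, \one),
\end{equation}
where $Z$ is smooth and projective and $N \in \QCoh(\Yyy \times Z)$ is connective. By \eqref{eq left adjoint} it is affine, with $C = \Sym(\Gamma_\sharp N)$.

\begin{lemma} \label{lm affine}
The following functors are affine.
\begin{enumerate}[label=(\roman*)]
\item \label{it module} The space of $T$-module structures on $F_\Aa$, where $F$ is a vector bundle on $\Yyy \times Z$ and $T$ is a right t-exact monad on $\QCoh(Z)$.
\item \label{it reduction} The space of factorizations of $E_\Aa$ through $\Rep(\GL(V)) \to \Rep(G)$, where $E : \Rep(\GL(V)) \to \QCoh(\Yyy) \otimes \Mod(\Lambda)$ is a tensor functor sending $V$ to a vector bundle.
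\end{enumerate}
\end{lemma}

\begin{proof}
\ref{it module} A module structure is a map from $T$ to the endomorphism algebra of $F_\Aa$, among algebras in the category of endofunctors of $\QCoh(Z)$ \cite[Section 4.7.1]{HA}. So the space of module structures takes colimits in $T$ to limits. The standard simplicial resolution writes $T$ as a colimit of free monads $\bigoplus_j N^{\circ j}$ on right t-exact functors $N$. For such a monad the space is $\Map(N(F)_\Aa, F_\Aa)$. This is \eqref{eq basic affine} for the connective complex $N(F) \otimes F^\vee$.

\ref{it reduction} The variety $\GL(V)/G$ is affine, so $\Rep(G)$ is the category of modules over its coordinate ring $C_0 \in \Rep(\GL(V))$. By \ref{T2}, our space is that of algebra maps $E(C_0)_\Aa \to \one$. Resolve $C_0$ by free commutative algebras on connective objects. The functor becomes a limit of functors $\Map(M_\Aa, \one)$, with $M$ a connective $\Lambda$-module on $\Yyy \times X$. The bar resolution writes $M$ as a colimit of modules induced from connective $\Oo$-modules, and for these we again get \eqref{eq basic affine}.
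\end{proof}

Fix a finite map $\pi : X \to \PP^d$ with $\pi^*\Oo(1) = \Oo_X(1)$; it is flat. Let $P$ be the Hilbert polynomial of a vector bundle of rank $n$ on $X$, possibly defined over an extension of $\CC$. Denote by $\Bbbb^{m,P}$ the derived stack of $m$-regular vector bundles on $\PP^d$ with Hilbert polynomial $P$, which we suppose non-empty. Let $\Mmm^{m,P} \subset \Mmm$ be its preimage under $\Ee \mapsto \pi_*\Ee_V$. These open substacks increase with $m$ and cover $\Mmm$. Put
\[
k_j = P(m+j) \quad (0 \leq j \leq d), \qquad H = \prod_j \GL_{k_j}.
\]

\begin{proposition} \label{pr regular}
\begin{enumerate}[label=(\roman*)]
\item \label{it R} There is a stack $\Rrr^{m,P} = \Spec(C)/H$, with $C$ connective, such that $\Rrr^{m,P}(\Aa)$ is the space of objects $F \in \Aa \otimes \QCoh(\PP^d)$ for which $\RG(F(m+j))$ has rank $k_j$ for $0 \leq j \leq d$. It contains $\Bbbb^{m,P}$ as a quasi-compact open substack.
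\item \label{it M} The morphism $\Mmm^{m,P} \to \Bbbb^{m,P}$ is affine, and $\Mmm^{m,P}(\Aa)$ is the subspace of those $\Ee \in \Fam(\Aa)$ such that $\pi_*\Ee_V$ lies in $\Bbbb^{m,P}(\Aa)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\ref{it R} By \cite{beilinson}, the functor
\[
\QCoh(\PP^d) \longrightarrow \Vect^{d+1}, \qquad F \longmapsto \big(\RG(F(m+j))\big)_{0 \leq j \leq d},
\]
is monadic. The monad is given by the Beilinson algebra $\bigoplus_{i,j} H^0(\Oo(i-j))$, so it is t-exact. Apply Lemma \ref{lm affine}\ref{it module} with $\Yyy = BH$ and $Z$ a set of $d+1$ points. Together with \ref{T1}, this gives $\Rrr^{m,P}$. The ring $H^0(C)$ classifies module structures over a finite-dimensional algebra, so it is finitely generated.

Beilinson's resolution of the diagonal shows that the universal object on $\Rrr^{m,P} \times \PP^d$ is perfect. The locus where its derived fibre is an $m$-regular vector bundle is therefore open, and it is quasi-compact. A polynomial of degree $d$ is determined by $d+1$ values. So, by cohomology and base change, this locus is $\Bbbb^{m,P}$.

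\ref{it M} The functor $\pi_* : \Mod(\Lambda) \to \QCoh(\PP^d)$ is monadic, with the right t-exact monad $\pi_*(\Lambda \otimes \pi^*(-))$. Lemma \ref{lm affine}\ref{it module} gives an affine morphism $\Nnn \to \Bbbb^{m,P}$ such that $\Nnn(\Aa)$ is the space of objects $E \in \Aa \otimes \Mod(\Lambda)$ with $\pi_*E \in \Bbbb^{m,P}(\Aa)$.

The universal $E$ on $\Nnn \times X$ is flat over $\Nnn$ and finitely presented. Its fibres are maximal Cohen--Macaulay sheaves on a smooth variety, so they are locally free. Hence $E$ is a vector bundle, and its rank is $n$ by the choice of $P$. By \ref{T1}, applied to $\QCoh(\Nnn) \otimes \Mod(\Lambda)$, it defines a tensor functor out of $\Rep(\GL(V))$. Applying \ref{T1} to $\Aa \otimes \Mod(\Lambda)$ as well, we see that $\Nnn(\Aa)$ is a subspace of the space of families for the group $\GL(V)$.

Lemma \ref{lm affine}\ref{it reduction} now gives an affine morphism $\Nnn' \to \Nnn$ such that $\Nnn'(\Aa)$ is the subspace of $\Fam(\Aa)$ in the statement. For connective $R$, a morphism $\Spec(R) \to \Nnn'$ is an element of $\Nnn'(\Mod(R))$ whose image in $\Bbbb^{m,P}(\Mod(R))$ comes from a morphism of stacks. Hence $\Nnn' = \Mmm^{m,P}$.
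\end{proof}

\subsection{The universal property of the moduli stack}

The boundedness argument begins with a description of the families over a periodic field.

\begin{lemma} \label{lm periodic family}
Let $\kappa = k[u^{\pm 1}]$, and let $E \in \Mod(\kappa) \otimes \QCoh(X)$ have rank $n$. Then the odd cohomology sheaves of $E$ vanish, and its cohomology sheaf $E^0$ in degree $0$ is a vector bundle of rank $n$ on $X_k$. If $E^0$ is $m$-regular with Hilbert polynomial $P$, then $\pi_*E \in \Bbbb^{m,P}(\Mod(\kappa))$.
\end{lemma}

\begin{proof}
The object $E$ is dualizable by \ref{T1}, so its cohomology sheaves are coherent on $X_k$. Fix a closed point of $X_k$, with local parameters $t_1, \dots, t_d$. Let $M_0$ be the stalk of $E$ there, and $M_i$ the cone of $t_i$ on $M_{i-1}$. The fibre $M_d$ is a module of rank $n$ over a periodic field. It has no odd part, since exterior powers of an odd line do not vanish.

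Suppose that $M_i$ has no odd cohomology. Then $t_i$ is surjective on the odd cohomology of $M_{i-1}$, which vanishes by Nakayama's lemma. Moreover $t_i$ is injective on $H^0(M_{i-1})$, with cokernel $H^0(M_i)$. By descending induction, $M_0$ has no odd cohomology and $t_1, \dots, t_d$ is a regular sequence on $H^0(M_0)$. So $H^0(M_0)$ is free of rank $n$.

Put $F = \pi_*E$ and suppose that $E^0$ is $m$-regular. For $j \geq 0$, the hypercohomology spectral sequence shows that $\RG(F(m+j))$ has no odd cohomology, and that
\begin{equation} \label{eq sections}
H^0\big(\RG(F(m+j))\big) = H^0\big(\PP^d_k, \pi_*E^0(m+j)\big),
\end{equation}
compatibly with multiplication by linear forms. Thus $\RG(F(m+j)) \cong \kappa^{k_j}$, and $F$ is classified by some $\psi \in \Rrr^{m,P}(\Mod(\kappa))$.

After choosing bases, \ref{T1} and \ref{T2} show that $\psi$ is given by an algebra map $C \to \kappa$. Since $C$ is connective, this map factors through $\tau^{\leq 0}\kappa = k[u]$. So $\psi$ factors through pull-back along a morphism of stacks $y : \Spec(k[u]) \to \Rrr^{m,P}$.

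Let $F'$ be the complex classified by $y$, so that $F = F'[u^{-1}]$, and let $F'' = F' \otimes_{k[u]} k$. For $0 \leq j \leq d$, the maps $F'' \leftarrow F' \to F$ give $k^{k_j} \leftarrow k[u]^{k_j} \to \kappa^{k_j}$ after applying $\RG(-(m+j))$. They are isomorphisms in degree $0$. By \eqref{eq sections}, $F''$ and $\pi_*E^0$ correspond to the same ordinary module over the Beilinson algebra. Hence $F'' \cong \pi_*E^0$. The only point of $\Spec(k[u])$ therefore maps to the open substack $\Bbbb^{m,P}$, and $y$ factors through it.
\end{proof}

We can now prove the result from which Theorems \ref{tm equivalence} and \ref{tm criterion} will be derived.

\begin{theorem} \label{tm universal}
Let $\Aa$ be a tensor category.
\begin{enumerate}[label=(\roman*)]
\item \label{it mono} For every quasi-compact open $\Uuu \subset \Mmm$, the map $\Uuu(\Aa) \to \Fam(\Aa)$ is the inclusion of a subspace.
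\item \label{it bounded} A family $\Ee \in \Fam(\Aa)$ lies in $\Uuu(\Aa)$ for some such $\Uuu$ if and only if the objects $W_0(\Ee), \dots, W_d(\Ee)$ are Schur-finite.
\end{enumerate}
\end{theorem}

\begin{proof}
\ref{it mono} The stack $\Uuu$ is contained in a finite disjoint union $\bigsqcup_P \Mmm^{m,P}$. By \ref{T3}, we may assume that it equals this union. An element of $\Uuu(\Aa)$ consists of orthogonal idempotents $e_P \in \End(\one)$ with sum $1$, together with elements of $\Mmm^{m,P}(e_P\Aa)$. On $\Uuu$, the idempotents are polynomials in the categorical dimensions of $W_0, \dots, W_d$. So the $e_P$ are determined by the family, and we conclude by Proposition \ref{pr regular}\ref{it M}.

\ref{it bounded} The condition is necessary, because the $W_j$ are perfect complexes on $\Uuu$. For the converse, suppose that $S_\lambda(W_j(\Ee)) = 0$ for $0 \leq j \leq d$. It is enough to treat the universal case, in which $\Aa$ is the quotient of $\Hh$ by these objects. Then $\one$ is compact, by Lemma \ref{lm rigid}. Let $E \in \Aa \otimes \QCoh(X)$ be the $\Oo$-module underlying $\Ee_V$, and put $F = \pi_*E$. By Proposition \ref{pr regular}\ref{it M}, it suffices to split $\Aa$ into finitely many factors, on each of which $F$ belongs to some $\Bbbb^{m,P}(\Aa)$.

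\smallskip
{\em Step 1: reduction to a moderate category.} Let $\Aa' \subset \Aa$ be the full tensor subcategory generated by $W_0, \dots, W_d$ and their duals. It is moderate. For any line bundle $L$, the sum of $d+1$ consecutive twists of $L$ is a compact generator $\Gg_0$ of $\QCoh(X)$. The functor $\mathbf{R}\mathrm{Hom}(\Gg_0, -)$ identifies $\Aa \otimes \QCoh(X)$ with the modules in $\Aa$ over the dg algebra of endomorphisms of $\Gg_0$. So $\Aa' \otimes \QCoh(X)$ is the full subcategory of objects that this functor sends into $\Aa'$. It contains $E$, and by \eqref{eq left adjoint} it contains $E^\vee$. Hence $E$ is an object of rank $n$ in it. The rest of the argument uses only $E$, so we replace $\Aa$ by $\Aa'$.

\smallskip
{\em Step 2: the Hilbert polynomial.} Let $w_j \in \End(\one)$ be the categorical dimension of $W_j$. The dimension of $S_\lambda(W_j)$ is a non-zero polynomial evaluated at $w_j$. So $w_0, \dots, w_d$ generate a finite-dimensional algebra. Splitting $\Aa$ by its idempotents, we may assume that this algebra is local. Then each $w_j$ takes the same value at all points $x$. By Lemma \ref{lm periodic family} and the hypercohomology spectral sequence, this value is $\chi(E^0_x(j))$, where $E_x$ is the image of $E$ under $x$. So all the bundles $E^0_x$ have the same Hilbert polynomial $P$.

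For $m$ such that the $k_j = P(m+j)$ are positive, define the dualizable object
\[
Q_m := \bigoplus_{j=0}^d \Big( \wed^{k_j+1} W_{m+j} \, \oplus \, \mathrm{cone}\big( \wed^{k_j} W_{m+j} \otimes \wed^{k_j} W_{m+j}^\vee \to \one \big) \Big),
\]
where the maps are the evaluations. A tensor functor kills $Q_m$ if and only if it sends each $W_{m+j}$ to an object of rank $k_j$. Over $\Aa/\langle Q_m \rangle$, the object $F$ is therefore classified by a tensor functor $\varphi_m$ out of $\QCoh(\Rrr^{m,P})$. Let $\mathcal{K}_m$ be a Koszul complex for the open substack $\Bbbb^{m,P}$, as in \ref{T3}. By Section \ref{sc tensor}, there is a dualizable object $Q'_m \in \Aa$ with
\[
\Aa/\langle Q'_m \rangle = \big(\Aa/\langle Q_m \rangle\big) / \langle \varphi_m(\mathcal{K}_m) \rangle .
\]
Thus a tensor functor $\Aa \to \Aa_1$ kills $Q'_m$ if and only if it sends $F$ into $\Bbbb^{m,P}(\Aa_1)$.

\smallskip
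{\em Step 3: boundedness.} Each bundle $E^0_x$ is $m$-regular for some $m$. By Lemma \ref{lm periodic family}, every point kills some $Q'_m$. By Proposition \ref{pr points}\ref{it compact}, finitely many values of $m$ suffice; let $m_0$ be the largest. For $m \leq m_0$ we have $\Bbbb^{m,P} \subset \Bbbb^{m_0,P}$, so a point that kills $Q'_m$ also kills $Q'_{m_0}$. Hence $Q'_{m_0}$ vanishes at every point. It is zero by Proposition \ref{pr points}\ref{it detect}, which means that $F \in \Bbbb^{m_0,P}(\Aa)$.
\end{proof}

\subsection{The Fourier--Mukai equivalence}

\begin{proof}[Proof of Theorem \ref{tm criterion}]
Let $\Uuu$ be quasi-compact. Choose $m$ and $k$ such that
\begin{equation} \label{eq Q}
Q := \wed^{k+1} \big( W_m \oplus \dots \oplus W_{m+d} \big) \in \Hh
\end{equation}
vanishes on $\Uuu$. All the $W_j$ are Schur-finite in $\Hh/\langle Q \rangle$. By Theorem \ref{tm universal}\ref{it bounded}, the tautological family over this quotient comes from a quasi-compact open $\Uuu'$, which we may take to contain $\Uuu$. By Theorem \ref{tm universal}\ref{it mono}, both sides of
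\begin{equation} \label{eq quotient}
\Hh/\langle Q \rangle \longrightarrow \QCoh(\Uuu')/\langle Q \rangle
\end{equation}
corepresent the subfunctor of $\Fam$ on which $Q$ vanishes. So \eqref{eq quotient} is an equivalence. By \ref{T3}, $\QCoh(\Uuu)$ is a further quotient by one compact object. This proves the first statement.

If an action factors through $\QCoh(\Uuu)$, then the $S_\lambda(W_j)$ act by zero for large $\lambda$. Conversely, if $S_\lambda(W_0), \dots, S_\lambda(W_d)$ act by zero, the action factors through the quotient $\Aa$ of $\Hh$ by these objects. By Theorem \ref{tm universal}\ref{it bounded}, the functor $\Hh \to \Aa$ factors through some $\QCoh(\Uuu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm equivalence}]
Flat bundles have vanishing rational Chern classes. Those of rank $n$ are therefore semistable $\Dd_X$-modules with Hilbert polynomial $P(j) = n\chi(\Oo_X(j))$, and they form a bounded family \cite[Section 3]{simpson}. So $m$ exists, and $\Mmm = \Mmm^{m+d,P}$ is quasi-compact.

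On $\Mmm$, the complex $\RG(X, \Ee_V \otimes \Gg)$ is a vector bundle of rank $k = n\chi(\Gg)$. Hence the object \eqref{eq Q} vanishes there, and \eqref{eq quotient} reads
\[
\Hh/\langle Q \rangle \cong \QCoh(\Mmm).
\]
This category is rigid. So $\Ff \mapsto \RG(\Mmm, \Ff \otimes -)$ identifies it with the category of functors $F : \Hh \to \Vect$ that vanish on the ideal $\langle Q \rangle$. The fusion system attached to $\Ff$ in this way is $\Phi(\Ff)$.

By Lemma \ref{lm rigid}, the ideal is generated by the objects $Q \otimes \RG(X^I, \Ee_I(U) \otimes \Ff')$, with $\Ff'$ perfect. The value of $F$ on such an object is $\RG(X^I, N \otimes \Ff')$, where $N$ is the left-hand side of \eqref{eq vanishing}. It is zero for all $\Ff'$ if and only if $N = 0$.
\end{proof}

\begin{remark}
The same argument applies to any $\Lambda$ and any quasi-compact open $\Uuu$. It shows that $\Phi$ is fully faithful on $\QCoh(\Uuu)$, with image the fusion systems that vanish on the ideal of Theorem \ref{tm criterion}.
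\end{remark}

\section{Spectral decomposition of Hecke actions}
\label{sc spectral}

\subsection{The exact case}

Here the vanishing of a Schur functor comes from applying Serre's vanishing theorem both to $\Ee_V$ and to its dual.

\begin{proof}[Proof of Theorem \ref{tm automatic}\ref{it exact}]
Let $\Cc = \Mod(A)$ with $A$ connective. We say that $Q \in \Hh$ has {\em degree $\leq t$} if $Q * A$ lies in degrees $\leq t$. Then $Q$ maps $\Cc^{\leq 0}$ into $\Cc^{\leq t}$. So these bounds add under tensor products, and they pass to extensions and retracts.

Let $Z \subset X$ be smooth and closed, of pure dimension $e$. We first recall why a compact connective object $E \in \Mod(A) \otimes \QCoh(Z)$ has $\RG(Z, E(j))$ connective for $j \gg 0$. Its cohomology sheaf in degree $0$ is finitely generated over $A \otimes \Oo_Z$. Clearing denominators on the standard affine charts gives a map to $E$ from a finite sum of objects $A \otimes \Oo_Z(-i)$ which is surjective on that sheaf. The fibre of this map is again compact and connective. After $e$ such steps the remainder lies in degrees $\leq -e$, and the claim follows from Serre's theorem for the finitely many line bundles used.

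The objects $H_V(A)$ and $H_{V^*}(A)$ of $\Cc \otimes \QCoh(X)$ are connective by hypothesis. They are compact, since $\Ee_V$ and $\Ee_{V^*}$ are dualizable. Put $W^Z_j = \RG(Z, \Ee_V(j))$. The previous paragraph and \eqref{eq left adjoint} show that:
\begin{itemize}
\item $W^Z_j$ has degree $\leq 0$ for $j \gg 0$;
\item $(W^Z_j)^\vee$ has degree $\leq 0$ for all $j$, and degree $\leq -e$ for $j \ll 0$.
\end{itemize}

Let $\Aa$ be the quotient of $\Hh$ by all the compact objects that act by zero. We prove by induction on $e$ that every $W^Z_j$ is Schur-finite in $\Aa$. For $e = 0$ it is a finite sum of objects of rank $n$. For $e > 0$, the Koszul complex reduces us to the case $j \gg 0$, where $W^Z_j$ has degree $\leq 0$. Take $l$ so large that $(W^Z_{j-l})^\vee$ has degree $\leq -1$, and a smooth divisor $D \in |\Oo_Z(l)|$. There is a cofibre sequence
\[
(W^D_j)^\vee \longrightarrow (W^Z_j)^\vee \longrightarrow (W^Z_{j-l})^\vee .
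\]
By induction, there is a $\lambda$ such that $S_\lambda$ of the first term acts by zero. Every other summand in \eqref{eq LR} involves the third term, and so has degree $\leq -1$. Hence $Q = S_\lambda(W^Z_j)$ has degree $\leq 0$, while $Q^\vee$ has degree $\leq -1$. Since $Q$ is a retract of $Q \otimes (Q^\vee \otimes Q)^{\otimes i}$, it has degree $\leq -i$ for all $i$. So $Q * A = 0$, and $Q$ acts by zero.

Now take $Z = X$ and apply Theorem \ref{tm criterion}.
\end{proof}

\subsection{Growth of functors on $D$-modules}

A dg algebra is {\em finite cell} if, as a graded algebra, it is free on generators $x_1, \dots, x_s$, with $dx_i$ in the subalgebra generated by $x_1, \dots, x_{i-1}$. It is {\em homotopically finite} if it is a compact object of the $\infty$-category of dg algebras. Equivalently, it is a homotopy retract of a finite cell algebra \cite{TV}. We write $\DD_e$ for the Weyl algebra of differential operators on $\mathbb{A}^e$, filtered by total degree.

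\begin{definition}
A category $\Cc$ is {\em of Weyl type} if $\Cc \cong \Mod(A)$ with $A$ homotopically finite, and there is a conservative functor $\gamma : \Cc \to \Mod(\DD_e)$, for some $e \geq 1$, that preserves compact objects.
\end{definition}

The homotopical finiteness of categories of $D$-modules is announced in the introduction of \cite{efimov}. We include a proof for smooth varieties.

\begin{lemma} \label{lm Weyl type}
The categories in Theorem \ref{tm automatic}\ref{it finite} are of Weyl type.
\end{lemma}

\begin{proof}
A smooth and proper dg algebra is homotopically finite \cite{TV}, and we can take $\gamma(M) = M \otimes_\CC \DD_1$.

Let $Y$ be a smooth variety. Cover it by finitely many affine open sets, each with a closed embedding in $\mathbb{A}^e$. For $D$-modules, let $\gamma$ be the sum of the direct images of the restrictions to these open sets. For quasi-coherent sheaves, first apply $\Dd_Y \otimes_{\Oo_Y} -$. By \cite[Theorem 1.4]{efimov}, $\QCoh(Y) \cong \Mod(A_0)$ with $A_0$ homotopically finite. It remains to prove the analogous statement for $D$-modules.

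The category $\QCoh(Y \times Y)$, with the convolution product, is that of $A_0$-bimodules. Algebras in it are dg algebras under $A_0$, and $\Dd_Y$ corresponds to an algebra $A$ with $\Mod(A) \cong \Mod(\Dd_Y)$. It suffices to show that $\Dd_Y$ is obtained from the unit $\Oo_Y$ by finitely many pushouts along augmentations $T(N) \to \Oo_Y$, where $T(N)$ is the free algebra on a perfect complex $N$. Indeed, $A$ is then compact under $A_0$, and hence compact.

Give $\Dd_Y$ the order filtration. We construct filtered algebras $D_i \to \Dd_Y$, starting from $D_0 = \Oo_Y$, which induce isomorphisms on $\gr_j$ for $j \leq i$. Let $N_i$ be the fibre of $F_i D_{i-1} \to F_i \Dd_Y$, placed in filtration $i$. Let $D_i$ be the pushout of $D_{i-1} \leftarrow T(N_i) \to \Oo_Y$. This leaves $\gr_j$ unchanged for $j < i$. It replaces $\gr_i$ by the cone of $N_i \to \gr_i D_{i-1}$, which is $\gr_i \Dd_Y$. So $\Dd_Y$ is the colimit of the $D_i$.

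To compute $N_i$, use the reduced bar construction, which sends an augmented algebra $S$ to the cone of $\Oo_Y \to \Oo_Y \otimes_S \Oo_Y$. It is the shifted functor of indecomposables, so it preserves colimits and sends $T(N)$ to $N[1]$. By induction its value on $\gr D_i$ is $\bigoplus_{j \leq i} N_j[2]$, with $N_j$ in weight $j$. Its value on $\gr \Dd_Y = \Sym^\bullet(\Tt Y)$ is $\bigoplus_{j \geq 1} \wed^j \Tt Y[j]$, by the Koszul resolution. Hence $N_i$ is $\wed^i \Tt Y[i-2]$, supported on the diagonal. It is perfect, and it vanishes for $i > \dim Y$.
\end{proof}

The number of generators of a $\DD_e$-module does not bound its number of summands, since every holonomic module is cyclic. One also has to control the degrees of the relations.

\begin{lemma} \label{lm degree bound}
There is a constant $b = b(e)$ with the following property. Let $L$ be a complex of free $\DD_e$-modules of total rank at most $s$, whose differentials have entries of degree at most $s$, where $s \geq 2$. If $M^{\oplus f}$ is a direct summand of $L$ in the derived category and $M \neq 0$, then $f \leq s^b$.
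\end{lemma}

\begin{proof}
Some cohomology module $L'$ of $L$ has a summand $M_0^{\oplus f}$ with $M_0 \neq 0$. Let $2e - j$ be the dimension of $M_0$. Then $\Ext^j(L', \DD_e)$ has dimension at most $2e - j$, and $\Ext^j(M_0, \DD_e)$ has dimension exactly $2e - j$ \cite[Chapter 2]{bjork}. So $f$ is at most the multiplicity of $\Ext^j(L', \DD_e)$.

We use \cite[Theorem 1]{CG} and the paragraph that follows it. They give a constant $b_0 = b_0(e)$ such that, for any admissible monomial order, a submodule of $\DD_e^l$ generated in degrees $\leq s$ has a Gr\"obner basis whose cardinality and degrees are at most $(sl)^{b_0}$. The coefficients of its Hilbert polynomial satisfy the same bound.

Apply this to the graph of a matrix, with an order that compares positions first. It follows that the kernel of the matrix has a set of generators whose cardinality and degrees are polynomial in the size and degree of the matrix. Two kernel computations give a presentation of $L'$. At most $j$ more give the first $j+1$ differentials of a free resolution. Two more, applied to the dual complex, give a presentation of $\Ext^j(L', \DD_e)$. The number of steps is bounded in terms of $e$. So this presentation has size and degree polynomial in $s$, and the same is then true of the multiplicity.
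\end{proof}

\begin{proposition} \label{pr growth}
Let $\Cc$ be of Weyl type, $T$ an endofunctor preserving compact objects, and $c$ a compact object. There is a constant $a$ such that, whenever $N \geq 1$ and $M^{\oplus f}$ is a direct summand of $T^N(c)$ with $M \neq 0$, one has $f \leq a^N$.
\end{proposition}

\begin{proof}
Write $A$ as a retract of a finite cell algebra $B = \CC\langle x_1, \dots, x_s \rangle$. Extension of scalars gives functors $\iota : \Cc \to \Mod(B)$ and $\rho : \Mod(B) \to \Cc$ which preserve compact objects and satisfy $\rho\iota \cong \mathrm{id}$. Put
\[
T' = \iota T \rho \oplus \iota T \rho[1], \qquad \gamma' = \gamma\rho \oplus \gamma\rho[1], \qquad c' = \iota c \oplus \iota c[1].
\]
Then $\gamma T^N(c)$ is a summand of $\gamma' T'^N(c')$. So is $\gamma(M)^{\oplus f}$, and $\gamma(M) \neq 0$.

We work with right modules. The objects $T'(B)$, $\gamma'(B)$ and $c'$ are compact and have class zero in $K_0$. By \cite{thomason}, they are represented by semi-free dg modules of finite rank; call the first two $P$ and $P'$. The functors $T'$ and $\gamma'$ are determined by the action of $B$ on these modules. Since $B$ is cofibrant, the actions are given by homomorphisms of dg algebras
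\[
B \longrightarrow \End_B(P), \qquad B \longrightarrow \End_{\DD_e}(P'),
\]
and then $T' = - \otimes_B P$ and $\gamma' = - \otimes_B P'$.

Choose bases, and measure elements of $B$ by their degree as polynomials in the $x_i$. Let $r \geq 2$ bound the ranks of $P$, $P'$ and $c'$, the degrees of the entries of their differentials, and the degrees of the entries of the matrices by which the $x_i$ act. An element of $B$ of degree $\leq l$ then acts by matrices with entries of degree $\leq rl$. So if a semi-free $B$-module has rank $\leq l$ and a differential with entries of degree $\leq l$, its tensor product with $P$ or $P'$ satisfies the same bounds with $rl$ in place of $l$.

Hence $\gamma' T'^N(c')$ satisfies the hypothesis of Lemma \ref{lm degree bound} with $s = r^{N+2}$. We obtain $f \leq r^{b(N+2)} \leq (r^{3b})^N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm automatic}\ref{it finite}]
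By Lemma \ref{lm Weyl type}, $\Cc$ is of Weyl type. Let $c$ be a compact generator, and let $W$ be one of $W_0, \dots, W_d$. Since $W$ is dualizable, the functor $T = W * -$ preserves compact objects.

Let $\lambda$ be the square partition of side $r$, and $N = r^2$. Its hook lengths are less than $2r$, and $N! \geq (N/3)^N$. The hook length formula gives
\[
f_\lambda \geq \frac{N!}{(2r)^N} \geq \Big( \frac{r}{6} \Big)^N .
\]
By \eqref{eq Schur-Weyl}, $(S_\lambda(W) * c)^{\oplus f_\lambda}$ is a summand of $T^N(c)$. For $r > 6a$, Proposition \ref{pr growth} forces $S_\lambda(W) * c = 0$. So $S_\lambda(W)$ acts by zero, and Theorem \ref{tm criterion} applies.

Finally, for $\Lambda = \Dd_X$ the category $\QCoh(\Mmm)$ is itself a quotient of $\Hh$. This gives the last assertion of the theorem in both cases.
\end{proof}

\subsection{Hecke actions of curves}

We finish with two consequences that can be stated without reference to the category $\QCoh(\Mmm)$. For $D$-modules on the stack of vector bundles, the first one is the vanishing conjecture of \cite{FGV}.

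\begin{corollary} \label{co curves}
Let $X$ be a curve of genus $g$ and $\Lambda = \Dd_X$. Consider a Hecke action on a non-zero category $\Cc$ as in Theorem \ref{tm automatic}.
\begin{enumerate}[label=(\roman*)]
\item If $E$ is an irreducible flat bundle of rank $r > n$, then the averaging functor $\Sym^N \RG_{\DR}(X, \Ee_V \otimes E)$ vanishes on $\Cc$ for $N > nr(2g-2)$.
\item There are a field $k \supset \CC$, a flat $G$-bundle $\sigma$ on $X_k$ and a non-zero object $c \in \Cc \otimes \Mod(k)$ with isomorphisms $H_U(c) \cong c \boxtimes_k \sigma_U$, compatible with tensor products of representations.
\end{enumerate}
\end{corollary}

\begin{proof}
The action factors through $\QCoh(\Mmm)$. At each point of $\Mmm$, the complex $\RG_{\DR}(X, \Ee_V \otimes E)$ has no cohomology in degrees $0$ and $2$, because $E$ is irreducible and $r > n$. So it is a vector bundle of rank $nr(2g-2)$ placed in degree $1$. This proves the first statement.

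By Proposition \ref{pr regular}, $\Mmm = Z/H$ with $Z$ quasi-affine and $H$ reductive. Since $X$ is a curve, $Z$ is quasi-smooth of finite type, so $\Oo_Z$ has bounded coherent cohomology. By Noetherian induction, $\Oo_Z$ lies in the localizing subcategory generated by the residue fields of $Z$. Moreover $\Oo_\Mmm$ is a summand of the direct image of $\Oo_Z$. Hence, given $c_0 \neq 0$ in $\Cc$, there is a point $\sigma : \Spec(k) \to \Mmm$ with $c := (\sigma_* k) * c_0 \neq 0$. The required isomorphisms follow from the projection formula.
\end{proof}

\end{document}
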